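# The inviscid limit for analytic vortex sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes solution starting from an analytic vortex sheet exists for a time independent of the viscosity $\nu$. It converges in $L^2$ to the Euler vortex sheet at the sharp rate $(\nu t)^{1/4}$. This holds in every dimension, for closed or periodic sheets of any shape and strength, and with vorticity allowed off the sheet. We also treat vortex layers, uniformly in thickness and viscosity. Both results follow from a theorem on bounded velocity fields that are analytic in $d-1$ directions and only measurable in the remaining one.

## 1. Introduction

Let $d\ge2$ and $\mathbb D=\mathbb T^{d'}\times\mathbb R^{d-d'}$, with $0\le d'\le d$. Functions on $\mathbb D$ are viewed as periodic functions on $\mathbb R^d$. A *solution* with viscosity $\nu\ge0$ is a bounded divergence-free field satisfying
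$$u(t)=e^{\nu t\Delta}u_0-\int_0^te^{\nu(t-s)\Delta}\,\mathbb P\operatorname{div}(u\otimes u)(s)\,ds.\tag{1}$$
For a bounded tensor $Q$, the Leray projection is the distribution
$$\mathbb P\operatorname{div}Q=\operatorname{div}Q+\int_0^\infty\nabla\operatorname{div}e^{\theta\Delta}\operatorname{div}Q\,d\theta.\tag{2}$$
For $\nu=0$, a solution is a weak solution of the Euler equations. For $\nu>0$ it is the unique bounded mild Navier–Stokes solution, and it is smooth for $t>0$ [13].

### Previous results

Vortex sheets suffer from the Kelvin–Helmholtz instability. Sulem, Sulem, Bardos and Frisch [21] constructed them for short times, for analytic data in two and three dimensions. Whether these solutions are limits of viscous flows has remained open. Sueur [20] states this as an important open problem; see also [16]. Enciso, Fernández and Meyer [11] raise it again, together with the question of estimates uniform in both layer thickness and viscosity. It is also a selection problem, since a sheet can give rise to infinitely many admissible weak Euler solutions [22].

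The best previous results known to us are the following.

* In the plane, for vorticity of one sign, a subsequence of viscous solutions converges to *some* weak Euler solution (Delort [10], Majda [17]). The limit is not identified.
* Convergence holds under symmetries that reduce the problem to linear equations, such as plane-parallel flow (Bardos, Titi and Wiedemann [2]).
* For general sheets, Sueur [20] proved convergence conditionally on two Kato-type hypotheses. Caflisch and Sammartino [5] derived and solved equations for the viscous layer, without proving convergence.
* At *zero* viscosity, thin layers converge to the sheet. This is due to Benedetto and Pulvirenti [3], Caflisch, Lombardo and Sammartino [4], and Enciso, Fernández and Meyer [11, 12]. The paper [12] treats dimension three.

### New results

Let $\Gamma\subset\mathbb D$ be a compact embedded real-analytic hypersurface, possibly disconnected. Assume that $\mathbb D\setminus\Gamma$ is the disjoint union of two open sets, each with boundary $\Gamma$. This is automatic in $\mathbb R^d$. For some $r_0>0$, put
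$$g^*(x)=\sum_\alpha \frac{r_0^{|\alpha|}}{\alpha!}|\partial^\alpha g(x)|.$$
An *analytic vortex sheet* is a bounded divergence-free field $u_0$ on $\mathbb D$ that is analytic off $\Gamma$ and has $(\nabla u_0)^*\in L^2\cap L^\infty(\mathbb D\setminus\Gamma)$.

This includes the Biot–Savart field of any analytic sheet strength in $\mathbb R^2$, $\mathbb R^3$, $\mathbb T\times\mathbb R$ or $\mathbb T^2\times\mathbb R$. Indeed, such a field is harmonic off $\Gamma$, extends analytically across $\Gamma$ from each side, and has gradient $O(|x|^{-2})$.

**Theorem 1 (sheets).** *Let $u_0$ be an analytic vortex sheet. There are $T,C>0$ such that, for every $\nu\in[0,1]$, equation (1) has a solution $u^\nu$ on $[0,T]$ with $|u^\nu|\le C$, and the following hold.*

*(a) The Euler solution $u^0$ is a vortex sheet carried by analytic hypersurfaces $\Gamma_t$. On each side of $\Gamma_t$ it is analytic, has bounded gradient, and has an analytic trace. The normal components of both traces equal the normal velocity of $\Gamma_t$. If $u_0$ is irrotational off $\Gamma$, then $u^0(t)$ is irrotational off $\Gamma_t$.*

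*(b) For $0\le t\le T$,*
$$\|u^\nu(t)-u^0(t)\|_{L^2(\mathbb D)}\le C(\nu t)^{1/4}.$$
*At distance at least $\delta$ from $\Gamma_t$, we have $|u^\nu-u^0|\le C_\delta\sqrt{\nu t}$.*

*(c) If the jump of $u_0$ is not identically zero, then $\|u^\nu(t)-u^0(t)\|_{L^2}\ge C^{-1}(\nu t)^{1/4}$.*

For irrotational sheets, (a) is the velocity formulation of the Birkhoff–Rott evolution [15, 21].

To state the general result, let $Z=(Z_1,\dots,Z_m)$ be bounded Lipschitz vector fields on $\mathbb D$. For a word $I=(i_1,\dots,i_k)$, write $Z^I=Z_{i_1}\cdots Z_{i_k}$ and $|I|=k$. If all the distributional derivatives $Z^Ig$ are locally bounded, the *jet* of $g$ is $\mathsf jg=(Z^Ig)_I$. Set
$$|\mathsf jg(a)|_\rho=\sum_I\frac{\rho^{|I|}}{|I|!}|Z^Ig(a)|,\qquad \|g\|_{\rho,E}=\big\||\mathsf jg|_\rho\big\|_E,\qquad\|g\|_\rho=\|g\|_{\rho,L^\infty}.$$
Throughout, $E$ is either $L^p(\mathbb D)$ with $1\le p\le\infty$, or $L^1_{\rm ul}$, whose norm is the supremum of the $L^1$ norms over unit cubes. Norms of vectors and matrices are summed over entries. Let $X_\rho$ be the Banach space with norm $\|\cdot\|_\rho$.

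The family $Z$ is *admissible with radius $r>0$* if $Z_l,DZ_l\in X_r$ and
$$\inf_{\mathbb D}\sum_{l_1<\dots<l_{d-1}}|Z_{l_1}\wedge\dots\wedge Z_{l_{d-1}}|^2>0.\tag{3}$$
We measure the continuity of the data under translations by
$$\omega_E(s)=\sup_{|h|\le s}\ \sum_{g\in\{u_0,\,Z_l,\,DZ_l\}}\big\||\mathsf jg(\cdot+h)-\mathsf jg|_r\big\|_E .$$

**Theorem 2 (general data).** *Let $Z$ be admissible with radius $r$, and let $K>0$. There are $T,C,\rho_1>0$, depending only on $Z,r,K$, with the following property. For every divergence-free $u_0$ with $\|u_0\|_r\le K$ and every $\nu\ge0$, there are a solution $u^\nu$ on $[0,T]$ and uniformly bi-Lipschitz maps $\Phi^\nu_t=\mathrm{id}+\psi^\nu_t$ such that*
$$\|u^\nu(t)\circ\Phi^\nu_t-e^{\nu t\Delta}u_0\|_{\rho_1}+\|\psi^\nu_t\|_{\rho_1}+\|D\psi^\nu_t\|_{\rho_1}\le Ct.\tag{4}$$
*If $p<\infty$ and $\omega_{L^p}(s)\to0$ as $s\to0$, then $u^\nu\to u^0$ in $L^\infty(0,T;L^p)$ as $\nu\to0$. On $\mathbb T^d$ this hypothesis always holds.*

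For example, $Z=(\partial_1,\dots,\partial_{d-1})$ covers bounded data on $\mathbb T^d$ that are uniformly analytic in $x_1,\dots,x_{d-1}$ and measurable in $x_d$.

For sheets we use a defining function $f$ of $\Gamma$, constructed in Lemma 6. For small $z\ge0$, consider the family
$$\partial_if\,\partial_j-\partial_jf\,\partial_i,\qquad (f^2-z^2)_+\,\partial_j\qquad(1\le i,j\le d).\tag{5}$$

**Theorem 3 (layers).** *Let $u_0,u^0$ be as in Theorem 1. Fix $K$ and sufficiently small $z\ge0$ and $r>0$, and use the family (5). There are $T,C>0$ with the following property. Suppose that $\tilde u_0$ is divergence-free, $\|\tilde u_0\|_r\le K$, and*
$$\varepsilon:=\|\tilde u_0-u_0\|_{r,L^2}^2+\|\tilde u_0-u_0\|_{r,L^1_{\rm ul}}\le1 .$$
*Then for $0<\nu\le1$ the solution $\tilde u^\nu$ with datum $\tilde u_0$ exists on $[0,T]$, and*
$$\|\tilde u^\nu(t)-u^0(t)\|_{L^2}\le C(\varepsilon+\sqrt{\nu t})^{1/2}.$$

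Here $\varepsilon$ measures the thickness of the layer. If the jets of $\tilde u_0$ and $u_0$ differ by $O(s)$ in $L^2(\{|f|>s\})$, then $\varepsilon=O(s)$. In $\{|f|<z\}$ the fields (5) differentiate only along level sets of $f$, so no regularity is required across the layer. No relation between $\varepsilon$ and $\nu$ is needed.

These are short-time results. We do not claim convergence up to the first singularity of the sheet. We also do not identify the profile inside the viscous layer more precisely than (4).

### Method

The starting point is the treatment of incompatible wall data by Argenziano, Cannone and Sammartino [1], which builds on [6, 19]. They absorb the initial discontinuity into an explicit solution of the heat equation. They then construct the remainder by a Cauchy–Kowalevski argument with Gaussian kernels. The singular derivatives are harmless because they multiply factors that vanish at the singularity.

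We view a vortex sheet as an incompatibility between its two sides. The explicit singular part is $e^{\nu t\Delta}u_0$, and (4) is the corresponding decomposition. The new difficulty is that the discontinuity moves.

We therefore evaluate Duhamel's formula in a frame that moves with the normal part $w$ of the velocity. Incompressibility makes $w$ Lipschitz, uniformly in $\nu$. The gradient of the heat kernel then appears multiplied by the vanishing factor $w(x)-w(y)$, and the equation loses only one tangential derivative.

Describing regularity by a family of vector fields is due to Chemin [8]; see [9] for viscous vortex patches. That Euler layers need analyticity only tangentially is the key observation of [11]. The iteration in Section 5 is that of Nirenberg and Nishida [18].

## 2. Jets and orders

In Sections 2–6, constants depend only on $Z,r,K$. We sum over repeated coordinate indices and write $(Dv)_{ij}=\partial_jv_i$.

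Let $\mathcal A_\rho$ be the space of families of numbers $\mathbf b=(b_I)$ with $|\mathbf b|_\rho=\sum_I\rho^{|I|}|b_I|/|I|!<\infty$. Define
$$(\mathbf b\mathbf c)_I=\sum_{S\subset\{1,\dots,|I|\}}b_{I|S}\,c_{I|S^c},$$
where $I|S$ is the subword in positions $S$. By the binomial formula, $\mathcal A_\rho$ is a commutative unital Banach algebra.

The Leibniz and chain rules hold for Lipschitz fields acting on locally bounded functions whose derivatives along those fields are locally bounded. This follows by mollification and Friedrichs' lemma. Hence
$$\mathsf j(g_1g_2)=\mathsf jg_1\,\mathsf jg_2,\qquad|\mathsf j(Z_lg)|_{\rho-\sigma}\le\sigma^{-1}|\mathsf jg|_\rho .\tag{6}$$
The inequality follows from $(k+1)\sigma(\rho-\sigma)^k\le\rho^{k+1}$.

We estimate differences and translations at the same time. For $h\in\mathbb R^d$ and a norm $E$, put
$$\delta^h_\rho(g,\tilde g)=\big\||\mathsf jg(\cdot+h)-\mathsf j\tilde g|_\rho\big\|_E,\qquad\zeta(h)=\sum_l\big[\delta_r^h(Z_l,Z_l)+\delta_r^h(DZ_l,DZ_l)\big].$$
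These quantities may be infinite. Note that $\zeta(0)=0$.

Define an operator on matrix-valued functions by $L_lA=Z_lA+A\,DZ_l$. Set
$$\mathbf A=(L^I\mathrm{Id})_I,\qquad\boldsymbol\mu=\big((Z+\operatorname{div}Z)^I1\big)_I .$$

**Lemma 1.** *For small $\rho$,*
$$|\mathbf A-\mathrm{Id}|_\rho+|\boldsymbol\mu-1|_\rho\le C\rho,\qquad \big\||\mathbf A(\cdot+h)-\mathbf A|_\rho+|\boldsymbol\mu(\cdot+h)-\boldsymbol\mu|_\rho\big\|_E\le C\zeta(h).$$
*If $g$ is Lipschitz and $Dg\in X_\rho$, then*
$$D(\mathsf jg)=\mathsf j(Dg)\,\mathbf A.\tag{7}$$

*Proof.* By (6), for $\rho\le r$ the operators $L_l$ and $Z_l+\operatorname{div}Z_l$ map $X_\rho$ to $X_{\rho-\sigma}$ with norm at most $C/\sigma$. The same is true for the submultiplicative norms $\|g\|_\rho+\kappa^{-1}\delta^h_\rho(g,g)$, for any $\kappa>\zeta(h)$.

Apply this $k=|I|\ge1$ times with $\sigma=r/(2k)$. The entries $A_I,\mu_I$ are bounded by $(Ck)^k$, and their $h$-differences are bounded in $E$ by $(Ck)^k\zeta(h)$. Since $k^k\le e^kk!$, summation gives both estimates.

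Finally, $D(Z_lg)=L_l(Dg)$ and $L_l(BA)=(Z_lB)A+B\,L_lA$. Iterating from $Dg=Dg\cdot\mathrm{Id}$ gives (7). ∎

### States

A *state* is a pair $q=(V,\psi)$ of vector fields with $\operatorname{div}V=0$. Norms and distances of states are those of the triple $(V,\psi,D\psi)$. Let $\mathcal B_\rho$ be the set of states with
$$\|V\|_\rho\le R,\qquad\|\psi\|_\rho+\|D\psi\|_\rho\le\eta.$$
The constants $\eta\le1/4$ and $R$ are fixed below. To a state we associate
$$\Phi=\mathrm{id}+\psi,\quad F=D\Phi,\quad J=\det F,\quad U=J^{-1}FV,\quad u=U\circ\Phi^{-1},\quad Y_l=(FZ_l)\circ\Phi^{-1}.$$
We call $a$ the reference variable and $x=\Phi(a)$ the physical variable. For a function $g$ of $x$, write $\hat g=g\circ\Phi$. **Jets, norms and distances of a function $g$ of $x$ always mean those of $\hat g$.** Derivatives and heat operators applied to $g$ act in $x$.

The Piola transform is $\Phi^*v=JF^{-1}\hat v$. Changing variables in $\int v\cdot\nabla\varphi\,dx$ gives
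$$\operatorname{div}(\Phi^*v)=J\,\widehat{\operatorname{div}v}\tag{8}$$
whenever either side is a bounded function. Since $V=\Phi^*u$, we have $\operatorname{div}u=0$.

For $\gamma=(l_1<\dots<l_{d-1})$, define the vector $n_\gamma$ by $n_\gamma\cdot v=\det(Y_{l_1},\dots,Y_{l_{d-1}},v)$. Let $\mathcal D=\sum_\gamma|n_\gamma|^2$.

Fix $\rho_0\le r$ and $\eta$ small, depending only on $Z$ and $r$, so that the following hold on $\mathcal B_\rho$ for $\rho\le\rho_0$:

* Lemma 1 applies, and $|\mathsf jF\,\mathbf A-\mathrm{Id}|_\rho\le1/10$.
* The jets $\mathsf jJ$ and $\mathsf j\hat{\mathcal D}$ have uniformly bounded inverses in $\mathcal A_\rho$.

The second property follows from a Neumann series. Indeed, these two jets lie within $C(\rho_0+\eta)$ of the scalar $1$ and of the sum in (3), respectively.

**Definition.** A quantity $g=g[q]$ *has order $k$* if, for all $0<\sigma<\rho\le\rho_0$, all $q,\tilde q\in\mathcal B_\rho$, and all $h$ and $E$,
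$$\|g[q]\|_{\rho-\sigma}\le C\sigma^{-k},\qquad\delta^h_{\rho-\sigma}(g[q],g[\tilde q])\le C\sigma^{-k}\big(\delta^h_\rho(q,\tilde q)+\zeta(h)\big).\tag{9}$$

By (6), orders add under products, and $Z_l$ raises the order by one. The quantities
$$Z_l,\ DZ_l,\ F^{\pm1},\ J^{\pm1},\ u,\ Y_l,\ n_\gamma,\ \mathcal D^{-1}$$
have order $0$. For the inverses, use $\mathbf b^{-1}-\mathbf c^{-1}=\mathbf b^{-1}(\mathbf c-\mathbf b)\mathbf c^{-1}$. Since $\hat Y_l=Z_l\Phi$, we have $\widehat{DY_l}=(L_lF)F^{-1}$. Thus $DY_l$ has order $1$.

Call a field *tangential* if it has the form $\Xi=\sum_lc_lY_l$ with all $c_l$ of order $0$. By (8),
$$\widehat{\operatorname{div}(g\,\Xi)}=J^{-1}\sum_l(Z_l+\operatorname{div}Z_l)(J\hat c_l\hat g).$$
Consequently:
$$\text{if $g$ has order $k$ and $\Xi$ is tangential, then $\operatorname{div}(g\,\Xi)$ has order $k+1$.}\tag{10}$$

## 3. The heat operator

Let $G_\tau$ be the heat kernel on $\mathbb R^d$. Define
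$$\mathcal C_\tau(w,g)(x)=\int\nabla G_\tau(x-y)\cdot\big(w(x)-w(y)\big)g(y)\,dy,$$
$$\omega_\rho(q;s)=\sup_{|h|\le s}\big[\delta^h_\rho(q,q)+\zeta(h)\big].$$

**Lemma 2.** *Let $g$ have order $k$. Let $w=w[q]$ be a bounded Lipschitz field such that $Dw$ has order $1$. The following hold uniformly in $\tau>0$.*

*(a) For $|\alpha|\le3$, the quantity $\tau^{|\alpha|/2}\partial^\alpha e^{\tau\Delta}g$ has order $k$. The quantity $\mathcal C_\tau(w,g)$ has order $k+1$.*

*(b) For $q\in\mathcal B_\rho$,*
$$\|e^{\tau\Delta}g-g\|_{\rho-\sigma,E}+\sigma\|\mathcal C_\tau(w,g)+g\operatorname{div}w\|_{\rho-\sigma,E}\le C\sigma^{-k}\omega_\rho(q;\sqrt\tau).$$

*(c) Take $\Phi=\mathrm{id}$ and $\rho\le\rho_0$. For all $v\in X_\rho$ we have $\|e^{\tau\Delta}v\|_{\rho,E}\le C_0\|v\|_{\rho,E}$, with $C_0$ independent of $R$. If $\|u_0\|_r\le K$, then $\|e^{\tau\Delta}u_0-u_0\|_{\rho,E}\le C\omega_E(\sqrt\tau)$.*

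*Proof. Step 1: formulas for the jets.* In the reference variable, each operator has the form $\int H(a,b)\,db$. The kernel $H$ is one of
$$\tau^{|\alpha|/2}(\partial^\alpha G_\tau)(\Phi(a)-\Phi(b))\,(J\hat g)(b),\qquad \nabla G_\tau(\Phi(a)-\Phi(b))\cdot(\hat w(a)-\hat w(b))\,(J\hat g)(b).$$
Integration by parts in $b$ gives, in distributions,
$$Z_l\int H\,db=\int\big(Z_l^a+Z_l^b+\operatorname{div}Z_l(b)\big)H\,db.$$
By iteration, the jet of the integral is $\int(\mathsf jH)(a,b)\,\boldsymbol\mu(b)\,db$. Here $\mathsf jH$ is the jet with respect to the fields $Z_l^a+Z_l^b$. The Gaussian bound in Step 2 justifies these integrations by parts.

Taking jets commutes with polynomials by (6), and hence with entire functions such as $\partial^\alpha G_\tau$. Put $b=a-\sqrt\tau y$, and write $\langle v\rangle=\int_0^1v(a-\theta\sqrt\tau y)\,d\theta$. By (7), for almost every $(a,y)$,
$$\mathsf j\Phi(a)-\mathsf j\Phi(b)=\sqrt\tau\,\mathbf Py,\qquad \mathsf j\hat w(a)-\mathsf j\hat w(b)=\sqrt\tau\,\mathbf Wy,$$
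where $\mathbf P=\langle\mathsf jF\,\mathbf A\rangle$ and $\mathbf W=\langle\mathsf j(\widehat{Dw}\,F)\,\mathbf A\rangle$. With $\mathbf g=\mathsf j(J\hat g)\boldsymbol\mu$, the two jets are therefore
$$\int(\partial^\alpha G_1)(\mathbf Py)\,\mathbf g(a-\sqrt\tau y)\,dy,\qquad\int\nabla G_1(\mathbf Py)\cdot\mathbf Wy\ \mathbf g(a-\sqrt\tau y)\,dy.\tag{11}$$

*Step 2: bounds.* Since $|\mathbf P-\mathrm{Id}|_\rho\le1/10$, we have $\big|\mathbf Py\cdot\mathbf Py-|y|^2\big|_\rho\le0.21|y|^2$. For any two such matrices, the exponential series in $\mathcal A_\rho$ gives
$$|\partial^\alpha G_1(\mathbf Py)|_\rho\le Ce^{-|y|^2/8},\qquad|\partial^\alpha G_1(\mathbf Py)-\partial^\alpha G_1(\tilde{\mathbf P}y)|_\rho\le C|\mathbf P-\tilde{\mathbf P}|_\rho\,e^{-|y|^2/8}.\tag{12}$$
The norms $E$ are translation invariant and satisfy Minkowski's inequality. So for each $y$, the jets $\mathbf P$, $\mathbf W$ and $\mathbf g(\cdot-\sqrt\tau y)$ satisfy the bounds (9) with exponents $0$, $1$ and $k$ respectively. Insert these bounds in (11), changing one factor at a time when estimating differences. This proves (a) and the first claim of (c).

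*Step 3: the limit $\tau\to0$.* Let $\mathbf K_\tau$ be either integral in (11). Let $\mathbf K_0$ be the same expression with $\tau=0$, so that all factors are evaluated at $a$. By (12) and the continuity of translations, $\mathbf K_\tau\to\mathbf K_0$ in $L^1_{\rm loc}$.

Each $Z_l$ is closed under this convergence. Hence $\mathbf K_0$ is the jet of its own entry at the empty word. Substituting $\xi=F(a)y$ shows that this entry is $\hat g$ for the first integral with $\alpha=0$, and $-\hat g\,\widehat{\operatorname{div}w}$ for the second.

The factors of $\mathbf K_\tau$ are averages of translates of the factors of $\mathbf K_0$, by vectors of length at most $\sqrt\tau|y|$. The triangle inequality gives $\omega_\rho(q;\sqrt\tau|y|)\le(1+|y|)\omega_\rho(q;\sqrt\tau)$. Now (12), together with (9) for $\tilde q=q$, proves (b). The same argument with $\mathbf g=\mathsf ju_0\,\boldsymbol\mu$ proves the second claim of (c). ∎

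We now fix $R=C_0K+1$.

## 4. The equation loses one tangential derivative

Define
$$M=\mathcal D^{-1}\sum_\gamma n_\gamma\otimes n_\gamma,\qquad w=Mu.$$
The matrix $M$ is symmetric with trace $1$. It has order $0$, and $DM$ has order $1$. Where the $Y_l$ span exactly a hyperplane, $w$ is the component of $u$ normal to that hyperplane.

The fields
$$\Xi^{kij}=M_{ki}e_j-M_{kj}e_i,\qquad\Theta^j=\sum_i\Xi^{iij}=(\mathrm{Id}-M)e_j,\qquad u-w=u_j\Theta^j\tag{13}$$
are tangential. To see this, apply Cramer's identity
$$\sum_{s=0}^d(-1)^s\det(v_0,\dots,v_{s-1},v_{s+1},\dots,v_d)\,v_s=0$$
to the $d+1$ vectors $Y_{l_1},\dots,Y_{l_{d-1}},e_i,e_j$. It expresses $n_{\gamma,i}e_j-n_{\gamma,j}e_i$ as a combination of the $Y_l$, with coefficients polynomial in the $Y_l$. Multiply by $n_{\gamma,k}/\mathcal D$ and sum over $\gamma$.

For bounded divergence-free $v$, set
$$\mathcal L_wv=\partial_j(w_jv-v_jw).$$
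This is the divergence of an antisymmetric tensor, so it is divergence-free. Set also
$$B=\operatorname{div}(u\otimes u)-\mathcal L_wu.$$

**Lemma 3.** *The quantities $Dw$, $B$ and $\mathbb PB$ have order $1$.*

*Proof.* Since $\operatorname{div}u=0$,
$$\partial_jw_k=\operatorname{div}(u_i\Xi^{kij})+\partial_i(u_iM_{kj})=\operatorname{div}(u_i\Xi^{kij})+u\cdot\nabla M_{kj}.$$
This has order $1$ by (10). The same rule applies to
$$B_k=\operatorname{div}\big(u_k(u-w)\big)+u\cdot\nabla w_k.$$
By its definition, $B$ also equals $\operatorname{div}Q$ for a tensor $Q$ of order $0$.

For every bounded $g$, expanding (13) gives the identity of distributions
$$\partial_k\partial_jg=\Delta(M_{jk}g)+\partial_k\operatorname{div}(g\,\Theta^j)+\partial_i\operatorname{div}(g\,\Xi^{jik}).$$
Take $g=B_j$ and sum over $j$. We obtain $\nabla\operatorname{div}B=\Delta(MB)+\operatorname{div}S$, where the tensor $S$ has order $2$ by (10). Splitting the integral in (2) at $\theta=\sigma^2$ gives
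$$\mathbb PB=B+(e^{\sigma^2\Delta}-1)(MB)+\int_0^{\sigma^2}\operatorname{div}e^{\theta\Delta}S\,d\theta+\int_{\sigma^2}^\infty\nabla\operatorname{div}\operatorname{div}e^{\theta\Delta}Q\,d\theta.$$
By Lemma 2(a), both estimates in (9) hold for $\mathbb PB$ with the factor
$$C\Big(\sigma^{-1}+\sigma^{-2}\int_0^{\sigma^2}\theta^{-1/2}d\theta+\int_{\sigma^2}^\infty\theta^{-3/2}d\theta\Big)=5C\sigma^{-1}.\qquad∎$$

For $\tau\ge0$ define
$$N_\tau=\mathcal L_we^{\tau\Delta}u-e^{\tau\Delta}\mathbb P\operatorname{div}(u\otimes u),\qquad\mathcal F_\tau(q)=(\Phi^*N_\tau,\ \hat w).$$
Each of the two terms of $N_\tau$ can be of size $\tau^{-1/2}$. The next proposition shows that their singularities cancel. We measure $\mathcal F_\tau(q)$ as a state, so its norm includes $D\hat w$.

**Proposition 4.** *The map $\mathcal F_\tau$ satisfies (9) with $k=1$ and a constant $L$ independent of $\tau\ge0$. Its first component is divergence-free. For $q\in\mathcal B_\rho$,*
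$$\|\mathcal F_\tau(q)-\mathcal F_0(q)\|_{\rho-\sigma,E}\le L\sigma^{-1}\omega_\rho(q;\sqrt\tau).\tag{14}$$
*Moreover, $(\tau,q)\mapsto\mathcal F_\tau(q)$ is continuous on $(0,\infty)\times\mathcal B_\rho$ in the norm $\|\cdot\|_{\rho-\sigma}$.*

*Proof.* Since $\mathcal L_wu$ is divergence-free, $\mathbb P\operatorname{div}(u\otimes u)=\mathbb PB+\mathcal L_wu$. Expanding the commutator of $\mathcal L_w$ with $e^{\tau\Delta}$ gives $N_0=-\mathbb PB$ and, for $\tau>0$,
$$N_\tau=\mathcal C_\tau(w,u)+(\operatorname{div}w-Dw)e^{\tau\Delta}u+e^{\tau\Delta}\big((Dw)u-\mathbb PB\big).$$
By Lemmas 2(a) and 3, $N_\tau$ has order $1$. So do $\Phi^*N_\tau$ and $D\hat w=\widehat{Dw}\,F$. The field $\Phi^*N_\tau$ is divergence-free by (8).

Next,
$$N_\tau-N_0=\big[\mathcal C_\tau(w,u)+u\operatorname{div}w\big]+(\operatorname{div}w-Dw)(e^{\tau\Delta}-1)u+(e^{\tau\Delta}-1)\big((Dw)u-\mathbb PB\big),$$
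so Lemma 2(b) gives (14).

Continuity in $q$ follows from (9) with $h=0$ and $E=L^\infty$. For continuity in $\tau$, write $\mathcal C_\tau(w,u)=w_j\partial_je^{\tau\Delta}u-\partial_je^{\tau\Delta}(w_ju)$. Then use $\partial_\tau e^{\tau\Delta}=\Delta e^{\tau\Delta}$ and Lemma 2(a). ∎

## 5. Construction of the solution

Fix $\nu\ge0$. We solve
$$q(t)=q_0(t)+\int_0^t\mathcal F_{\nu(t-s)}(q(s))\,ds,\qquad q_0(t)=(e^{\nu t\Delta}u_0,\,0).\tag{15}$$

### The iteration

Define $q_{n+1}$ by inserting $q_n$ in the right side of (15). Set
$$\beta=32L/\eta,\qquad\beta_n=(1-2^{-n-1})\beta,\qquad\lambda_n(t,\rho)=\rho_0-\rho-\beta_nt.$$
We claim that whenever $t,\rho>0$ and $\lambda_n(t,\rho)>0$,
$$q_n(t)\in\mathcal B_\rho,\qquad\|q_{n+1}(t)-q_n(t)\|_\rho\le L\Big(\frac{8L}\beta\Big)^n\frac t{\lambda_n(t,\rho)}.\tag{16}$$
On this region the iterates are continuous in $t>0$, so the integrals exist as Bochner integrals. This follows inductively from Proposition 4, the substitution $s=t\theta$, and dominated convergence.

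For $n=0$, (16) follows from Lemma 2(c) and Proposition 4. Assume it for all $j<n$. If $\lambda_n>0$, then $\lambda_j\ge(\beta_{j+1}-\beta_j)t=2^{-j-2}\beta t$. Therefore
$$\|q_n(t)-q_0(t)\|_\rho\le\frac{4L}\beta\sum_{j\ge0}\Big(\frac{16L}\beta\Big)^j\le\eta,$$
and $q_n(t)\in\mathcal B_\rho$.

At time $s<t$, apply Proposition 4 with the larger radius $\rho(s)=\rho+\lambda_n(s,\rho)/2$. Since $\lambda_{n-1}(s,\rho(s))\ge\lambda_n(s,\rho)/2$,
$$\|q_{n+1}(t)-q_n(t)\|_\rho\le L^2\Big(\frac{8L}\beta\Big)^{n-1}\int_0^t\frac{4s\,ds}{\lambda_n(s,\rho)^2}\le L^2\Big(\frac{8L}\beta\Big)^{n-1}\frac{4t}{\beta_n\lambda_n(t,\rho)}.$$
As $\beta_n\ge\beta/2$, this proves (16).

The iterates thus converge uniformly on the region where
$$\lambda(t,\rho):=\rho_0-\rho-\beta t>0.$$
The limit solves (15), and $q(t)\in\mathcal B_\rho$ there. Put $\rho_1=\rho_0/2$ and $T=\min(1,\rho_0/(4\beta))$. Summing (16) gives $\|q(t)-q_0(t)\|_{\rho_1}\le Ct$ for $t\le T$. Since $U-V=(J^{-1}F-\mathrm{Id})V$, estimate (4) follows.

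### The field $u$ solves (1)

The second component of (15) says that $\partial_t\Phi=\hat w$. Hence $\partial_tF=\widehat{Dw}\,F$ and $\partial_tJ=J\,\widehat{\operatorname{div}w}$. For a divergence-free field $v(s)$ that is smooth in $x$ and Lipschitz in $s$, it follows that
$$\partial_s(\Phi_s^*v)=\Phi_s^*(\partial_sv+\mathcal L_wv).\tag{17}$$

Let $\nu>0$, and let $\bar u(t)$ denote the right side of (1). By (2), $\|e^{\tau\Delta}\mathbb P\operatorname{div}Q\|_\infty\le C\tau^{-1/2}\|Q\|_\infty$. So $\bar u$ is bounded and divergence-free, and it is uniformly continuous in $x$ for each $t>0$.

Apply (17) to $v(s)=e^{\nu(t-s)\Delta}\bar u(s)$, which tends uniformly to $\bar u(t)$ as $s\uparrow t$. We get
$$\Phi_t^*\bar u(t)=e^{\nu t\Delta}u_0+\int_0^t\Phi_s^*\Big[\mathcal L_we^{\nu(t-s)\Delta}\bar u-e^{\nu(t-s)\Delta}\mathbb P\operatorname{div}(u\otimes u)\Big](s)\,ds.$$
Subtract this from the first component of (15). Since $w$ and $Dw$ are bounded,
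$$\|(u-\bar u)(t)\|_\infty\le C\int_0^t\big(1+(\nu(t-s))^{-1/2}\big)\|(u-\bar u)(s)\|_\infty\,ds.$$
The singular Gronwall lemma gives $u=\bar u$.

Let $\nu=0$. Then $q$ is $C^1$ in time at radius $\rho_1$, and $\partial_tV=-\Phi^*\mathbb PB$. For a test field $\varphi$, differentiate $\int u\cdot\varphi\,dx=\int FV\cdot\varphi(\Phi)\,da$. This gives
$$\frac d{dt}\int u\cdot\varphi=\int\big[(-\mathbb PB+(Dw)u)\cdot\varphi+u\cdot(D\varphi)w\big]=-\langle\mathbb PB+\mathcal L_wu,\varphi\rangle.$$
The right side equals $-\langle\mathbb P\operatorname{div}(u\otimes u),\varphi\rangle$, so (1) holds.

## 6. Stability and the proof of Theorem 2

**Proposition 5.** *Let $q$ solve (15) with datum $u_0$ and viscosity $0$. Let $\tilde q$ solve it with datum $\tilde u_0$ and viscosity $\nu$. Assume $\|u_0\|_r,\|\tilde u_0\|_r\le K$. Then, for $t\le T$,*
$$\delta^h_{\rho_1}(q(t),q(t))\le C\omega_E(|h|),\tag{18}$$
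$$\|\tilde q(t)-q(t)\|_{\rho_1,E}\le C\big(\|\tilde u_0-u_0\|_{r,E}+\omega_E(\sqrt{\nu t})\big).\tag{19}$$
*The same bounds hold with $U,\tilde U$ in place of $q,\tilde q$.*

*Proof.* Work on the region $\lambda>0$, $t\le t_1$, and put $\rho(s)=\rho+\lambda(s,\rho)/2$. Suppose that functions $\phi_n(t,\rho)\ge0$ satisfy $\phi_0\le\kappa/\lambda$ and
$$\phi_{n+1}(t,\rho)\le\frac\kappa{\lambda(t,\rho)}+L\int_0^t\frac{(\phi_n+\kappa/\lambda)(s,\rho(s))}{\rho(s)-\rho}\,ds.\tag{20}$$
Then $\phi_n\le2\kappa/\lambda$ for all $n$. Indeed, if this holds for $\phi_n$, the last term in (20) is at most
$$12L\kappa\int_0^t\lambda(s,\rho)^{-2}\,ds\le\frac{12L\kappa}{\beta\lambda(t,\rho)}\le\frac\kappa{\lambda(t,\rho)}.$$

First take $\phi_n=\delta^h_\rho(q_n(t),q_n(t))$. By Proposition 4 and $\lambda\le\rho_0$, (20) holds with $\kappa=\rho_0\omega_E(|h|)$. This gives
$$\omega_\rho(q_n(t);s)\le C\omega_E(s)/\lambda(t,\rho).\tag{21}$$

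Next take $\phi_n=\|\tilde q_n(t)-q_n(t)\|_{\rho,E}$. For $\tau\le\nu t_1$, write
$$\mathcal F_\tau(\tilde q_n)-\mathcal F_0(q_n)=[\mathcal F_\tau(\tilde q_n)-\mathcal F_\tau(q_n)]+[\mathcal F_\tau(q_n)-\mathcal F_0(q_n)].$$
Estimate the first bracket by (9) with $h=0$, and the second by (14) and (21). Estimate $\tilde q_0-q_0$ by Lemma 2(c). Then (20) holds with
$$\kappa=C\big(\|\tilde u_0-u_0\|_{r,E}+\omega_E(\sqrt{\nu t_1})\big).$$

Let $n\to\infty$ using Fatou's lemma, and take $t=t_1$ and $\rho=\rho_1$. This proves (18) and (19). The last claim follows from $U=J^{-1}FV$ and the algebra property. ∎

We now return to physical variables. Fix $t$ and $E=L^p$, and put $\ell=\|\tilde\psi-\psi\|_\infty$. Write
$$\tilde u-u=(\tilde U-U)\circ\tilde\Phi^{-1}+\big(U\circ\tilde\Phi^{-1}-U\circ\Phi^{-1}\big).$$
Let $U_\ell$ be a mollification of $U$ at scale $\ell$. By (18),
$$\|U-U_\ell\|_{L^p}+\ell\|\nabla U_\ell\|_{L^p}\le C\omega_{L^p}(\ell).$$
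The maps $\Phi^{-1}$ and $\tilde\Phi^{-1}$ differ by at most $2\ell$. Each is the identity plus a map with Lipschitz constant at most $1/3$, so their convex combinations are uniformly bi-Lipschitz. Integrating $\nabla U_\ell$ along these combinations gives
$$\|\tilde u(t)-u(t)\|_{L^p}\le C\big(\|\tilde u_0-u_0\|_{r,L^p}+\omega_{L^p}(\sqrt{\nu t})+\omega_{L^p}(\ell)\big).\tag{22}$$

**Proof of Theorem 2.** Existence and (4) were proved in Section 5. Take $\tilde u_0=u_0$. Since $\tilde\psi-\psi$ is uniformly bounded and Lipschitz,
$$\ell\le C\|\tilde\psi-\psi\|_{L^p}^{p/(p+d)}.$$
By (19), $\ell\to0$ uniformly in $t$ as $\nu\to0$. Then (22) gives the convergence. On $\mathbb T^d$, the jets of the data belong to $L^p(\mathbb T^d;\mathcal A_r)$, where translations are continuous. ∎

## 7. Sheets and layers

### The vector fields

**Lemma 6.** *There is a real function $f$ on $\mathbb D$ with a bounded holomorphic extension to a strip $|\operatorname{Im}x|<c$, such that:*

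* *$\Gamma=\{f=0\}$, and $\nabla f\ne0$ on $\Gamma$;*
* *at infinity, $|f|\to1$ and $\nabla f$ decays exponentially in the strip.*

*Proof.* Write $x=(x',x'')$, with $x''$ the nonperiodic variables. Let $\Psi(x)=(x',\tanh x'')$, with $\tanh$ applied componentwise. Near $\Gamma$, the map $\Psi$ agrees with a smooth diffeomorphism of $\mathbb D$. Hence $\Gamma'=\Psi(\Gamma)$ is a compact analytic hypersurface that also splits $\mathbb D$ into two sides. Its signed distance $\mathsf d$ is analytic on a tubular neighbourhood $O$.

By Cartan's Theorem B for real-analytic functions [7], $H^1(\mathbb D,C^\omega)=0$. Thus $\log|\mathsf d|=g_1-g_2$ on $O\setminus\Gamma'$, where $g_1$ is analytic on $\mathbb D\setminus\Gamma'$ and $g_2$ is analytic on $O$. Define $f_0=\pm e^{g_1}$ on the two sides, and $f_0=\mathsf de^{g_2}$ on $O$. This is an analytic defining function for $\Gamma'$.

The function $f_1=f_0\circ\Psi$ defines $\Gamma$. It is bounded and holomorphic in a strip, and bounded away from zero at infinity. Take $f=f_1\,(f_1^2+e^{-x''\cdot x''})^{-1/2}$ and shrink the strip. ∎

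Fix $z_1>0$ such that $\{|f|\le2z_1\}$ is compact and contains no critical point of $f$. Let $0\le z\le z_1$, and let $Z$ be the family (5). On $\{|f|\le2z_1\}$, the fields of the first kind span $\nabla f^\perp$. Elsewhere, $f^2-z^2\ge3z_1^2$. So (3) holds.

Let $\Sigma=\{f\in\{0,\pm z\}\}$, and let $g$ be one of $u_0,Z_l,DZ_l$. After decreasing $r_0$, we have $g^*\in L^\infty$ and $(\nabla g)^*\in L^2\cap L^\infty$ off $\Sigma$. All the fields are tangent to $\Sigma$, so the distributional derivatives $Z^Ig$ equal the classical ones off $\Sigma$.

Near a point $x\notin\Sigma$, each $Z_l$ agrees with a field that is bounded and holomorphic in a fixed strip. Apply Cauchy's estimate $k=|I|$ times to the Taylor series of $g$ at $x$, on polydiscs shrinking in equal steps. This gives $|Z^Ig(x)|\le(Ck)^kg^*(x)$. Applying it $k+1$ times to $g-g(x)$ gives $|\nabla Z^Ig(x)|\le(C(k+1))^{k+1}(\nabla g)^*(x)$. For small $r$ we conclude that, off $\Sigma$,
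$$|\mathsf jg|_r\le Cg^*,\qquad|\nabla\mathsf jg|_r\le C(\nabla g)^*.$$
Hence $Z$ is admissible and $u_0\in X_r$. Moreover,
$$|\mathsf jg(x+h)-\mathsf jg(x)|_r\le C|h|\int_0^1(\nabla g)^*(x+\theta h)\,d\theta+C\,\mathbf 1_{\{\operatorname{dist}(x,\Sigma)\le|h|\}}.$$
For bounded $s$, this yields
$$\omega_{L^2}(s)\le Cs^{1/2},\qquad\omega_{L^1_{\rm ul}}(s)\le Cs.\tag{23}$$

We also need the inequality
$$\|g\|_{L^\infty}\le C\big(\|g\|_{\rho_1,L^1_{\rm ul}}+\|Dg\|_{\rho_1,L^1_{\rm ul}}\big).\tag{24}$$
It follows from the elementary bound $\|g\|_{L^\infty}\le C\sum_{\alpha\in\{0,1\}^d}\|\partial^\alpha g\|_{L^1}$ on a box. Cover $\{|f|\le2z_1\}$ by finitely many boxes with coordinates $(y_1,\dots,y_{d-1},f)$. There each $\partial_{y_i}$ is a smooth combination of the $Z_l$, and the bound uses at most one derivative in $f$. On the rest of $\mathbb D$, every $\partial_j$ is a uniformly smooth multiple of some $Z_l$.

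### Proof of Theorem 1

Take $z=0$. Theorem 2 gives existence and the uniform bound. Put $\Gamma_t=\Phi_t^0(\Gamma)$.

*Part (a).* We drop the superscript $0$. Off $\Gamma$ the fields $Z_l$ span $\mathbb R^d$, so $U$ and $\Phi$ are smooth in space and $C^1$ in time there. Thus $u$ is a classical Euler solution off $\Gamma_t$.

By (13), $u-w=\sum_lc_lY_l$ with bounded $c_l$. In the reference variable, fluid particles therefore solve $\dot a=\sum_l\hat c_lZ_l(a)$. Since $|Z_lf|\le C|f|$, a particle off $\Gamma$ does not reach $\Gamma$ in either time direction.

Let $\Omega=Du-Du^{\mathsf T}$ off $\Gamma_t$. Then
$$Du=Du\,(\mathrm{Id}-M)+\Omega M+(M\,Du)^{\mathsf T}.$$
The first term is bounded because the $\Theta^j$ are tangential. The last is bounded because $M\partial_ju=\partial_jw-(\partial_jM)u$. Hence $|Du|\le C(1+|\Omega|)$, and the vorticity equation gives
$$|(\partial_t+u\cdot\nabla)\Omega|=|\Omega\,Du+Du^{\mathsf T}\Omega|\le C(1+|\Omega|)|\Omega|.$$
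Initially $\Omega$ is bounded. After decreasing $T$, both $\Omega$ and $Du$ are therefore bounded off $\Gamma_t$. If $\Omega$ vanishes initially, it stays zero.

In particular, $U$ has one-sided traces on $\Gamma$. For words in the fields of the first kind, the bounds
$$|Z^IU|+|Z^I\psi|\le C\rho_1^{-|I|}|I|!$$
hold uniformly on the level sets of $f$ near $\Gamma$. By Arzelà–Ascoli, they pass to the traces.

Such bounds imply analyticity whenever the fields are analytic and span the tangent space. Indeed, choose a basis among them and compose their flows to get analytic coordinates. Taylor's formula along each flow then gives a convergent power series. It follows that $\Phi_t|_\Gamma$ and both traces of $U$ are analytic, and likewise $\Phi_t$ and $U$ off $\Gamma$. Since $\Phi_t$ is bi-Lipschitz, $\Gamma_t$ is an embedded analytic hypersurface.

The $Y_l$ are continuous and tangent to $\Gamma_t$. So both traces of $u-w$ are tangent to $\Gamma_t$, while $\Gamma_t$ moves with velocity $w$. This proves (a).

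*Part (b).* Apply (19) with $E=L^1_{\rm ul}$, and then (23) and (24). This gives
$$\ell=\|\psi^\nu_t-\psi_t^0\|_\infty\le C\sqrt{\nu t}.$$
Now (22) with $p=2$ and (23) give the $L^2$ bound.

Away from $\Gamma$, all derivatives are controlled by the $Z_l$. By (19) and the Sobolev inequality, $|U^\nu-U^0|\le C_\delta\sqrt{\nu t}$ there. The function $U^0$ is Lipschitz there, and the two inverse maps differ by at most $2\ell$. This gives the pointwise bound when $\sqrt{\nu t}$ is small compared with $\delta$. Otherwise it follows from $|u^\nu|+|u^0|\le C$.

*Part (c).* By (4),
$$(u^\nu-u^0)(t)\circ\Phi^0_t=g-u_0+O(t),\qquad g=(e^{\nu t\Delta}u_0)\circ(\Phi^\nu_t)^{-1}\circ\Phi_t^0,$$
uniformly in space. The function $g$ has Lipschitz constant at most $C/\sqrt{\nu t}$.

Choose a patch of $\Gamma$, with unit normal $n$, on which the jump of $u_0$ has size at least $j_0>0$. Let $y$ lie in this patch, and let $0<s<c\sqrt{\nu t}$ with $c$ small. Between the two points $y\pm sn(y)$, the field $u_0$ changes by at least $3j_0/4$ and $g$ changes by at most $j_0/4$. So $|g-u_0|\ge j_0/4$ at one of these points.

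Decrease $T$ so that the $O(t)$ term is at most $j_0/8$. Then $|u^\nu-u^0|\ge j_0/8$ on a set of measure at least $c'\sqrt{\nu t}$. This proves (c). ∎

### Proof of Theorem 3

Increase $K$ so that $\|u_0\|_r\le K$. Theorem 2, applied with the family (5), gives a common existence time for the data $u_0$ and $\tilde u_0$.

The Euler solution it produces from $u_0$ is the $u^0$ of Theorem 1. Indeed, on a common time interval both are the $L^2$ limit of the same Navier–Stokes solutions.

By (19), (23) and (24), we have $\ell\le C(\varepsilon+\sqrt{\nu t})$. Then (22) and (23) give
$$\|\tilde u^\nu(t)-u^0(t)\|_{L^2}\le C\big(\varepsilon^{1/2}+(\nu t)^{1/4}+\ell^{1/2}\big)\le C(\varepsilon+\sqrt{\nu t})^{1/2}.\qquad∎$$
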